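\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}
\begin{center}
\textbf{\LARGE The minimal growth of entire solutions of third order algebraic differential equations}

\bigskip
Claude. Autonomous unpublished manuscript

\bigskip
\textbf{Abstract}
\end{center}

No transcendental entire solution of a third order algebraic differential equation satisfies
$\log M(r,f)=o((\log r)^2)$. The bound is sharp, and nothing is assumed about the coefficients or about regularity of growth.
On a compactification of the phase space adapted to Newton polyhedra, a slower solution would travel along finitely many curves at infinity.
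A monotone winding number forces it into a cycle on an algebraic surface, and this cycle is excluded by the Hodge index theorem.

\section{Introduction}

An algebraic differential equation of third order has the form
\begin{equation}
\mathcal P\Big(z,f,\frac{df}{dz},\frac{d^2f}{dz^2},\frac{d^3f}{dz^3}\Big)=0,
\label{ade}
\end{equation}
where $\mathcal P\neq0$ is a polynomial over $\C$. Among the entire solutions of such equations are the functions
\begin{equation}
f(z)=\sum_{n\in\Z}q^{n^2}w^n,\qquad z=w+w^{-1},\quad 0<|q|<1 .
\label{theta}
\end{equation}
Indeed, $R=(z^2-4)(\log f)_{zz}+z(\log f)_z$ is an elliptic function of $\log w$ with one double pole, so that $(z^2-4)R_z^2$ is a cubic polynomial in $R$.
The maximum modulus of (\ref{theta}) satisfies $\log M(r,f)\sim(\log r)^2/(4\log|1/q|)$.
Examples of this kind go back to Valiron \cite{Val}.

Problem 1.35 of Hayman and Lingham \cite{HL} asks for upper and lower estimates of the growth of solutions of algebraic differential equations.
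A transcendental entire solution has positive order if the equation is of first order (P\'olya \cite{Pol}) or of second order (Zimoglyad \cite{Zim}).
Transcendental meromorphic solutions of first order equations satisfy $(\log r)^2=O(T(r,f))$ by a theorem of Eremenko, see \cite{Ere,HL}.
The lower bounds of P\'olya and Popken apply in every order, but require algebraic Taylor coefficients \cite{Mah}.
We determine the lower estimate for entire solutions in order three, the first order in which solutions of order zero exist.

\begin{theorem}\label{main}
Every transcendental entire solution of (\ref{ade}) satisfies
\[
\limsup_{r\to\infty}\frac{\log M(r,f)}{(\log r)^2}>0 .
\]
\end{theorem}

By (\ref{theta}), every positive value of the limit occurs.
We do not treat equations of order four or more, general meromorphic solutions, or the lower limit in place of the upper limit.
The proof consists of
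\begin{itemize}
\item a compactification on which the region $1\ll\log|zf_z/f|\ll\log|z|\ll\log|f|$ shrinks to a finite union of curves,
\item a normalized winding number which never increases as a solution travels along these curves,
\item an obstruction to the cycles on which this number is constant.
\end{itemize}

In Sec.2, the compactification is constructed by blow-ups determined by Newton polyhedra.
In Sec.3, the solution is followed through the points where the curves meet.

In Sec.4, the solution is rescaled along one curve. The limit defines an affine structure on the curve.
The use of such structures to study single-valued solutions is due to Guillot and Rebelo \cite{GR}, and we apply their classification.

In Sec.5, the solution is shown to enter a cycle of curves on a surface. Its approximate properties are converted into exact properties of a rational vector field on that surface.

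In Sec.6, we prove that no such vector field exists.
The idea of applying the Hodge index theorem to a class obtained as a limit of leaves is McQuillan's \cite{McQ}, see also \cite{Bru}.
The closest result on vector fields is Guillot's theorem \cite{Gui} on single-valued solutions on surfaces.

\section{A compactification of the phase space}

Throughout the paper we suppose that $f$ is a transcendental entire solution of (\ref{ade}) with
\begin{equation}
\log M(r,f)=o((\log r)^2),
\label{slow}
\end{equation}
and we derive a contradiction. This section fixes the notation and the space on which $f$ is studied.

\subsection{Notation}

Put $z=e^t$, where $t\in\C/2\pi i\Z$, and $s=\mathrm{Re}\,t$. A prime denotes $d/dt$, and
\[
\sigma=f'/f,\qquad K=\C(z,f,f',f'',f''').
\]
By Zimoglyad's theorem $f$ satisfies no equation of order two. Hence $K$ is a differential field of transcendence degree $4$ over $\C$.
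Each $g\in K^*$ is a quotient of entire functions satisfying (\ref{slow}). It has $o(s)$ zeros and poles in $|z|\le e^s$, and Hadamard's theorem gives
\begin{equation}
\frac{g'}{g}=\sum_{a\in\C}\mathrm{ord}_a(g)\,\frac{z}{z-a}.
\label{had}
\end{equation}
The number $n(s)$ of zeros of $f$ in $|z|\le e^s$ tends to infinity, and so does $s^{-1}\log M(e^s,f)$.

To avoid repeated extraction of subsequences, we work in an ultrapower of $\C$ and use the language of nonstandard analysis \cite{Rob}.
The function $f$, the spaces and charts attached to it, and all exponents of monomials are standard, and $c$ denotes various standard nonzero constants.
From now on $s$ is infinitely large.
We write $a\simeq b$ if $a-b$ is infinitesimal, and $a\sim b$ if $a/b\simeq1$.
The symbols $O,\lesssim,\asymp$ refer to finite ratios, and $o,\ll$ to infinitesimal ratios. ``Near'' means infinitely close.
By \emph{overspill}, an internal property which holds for all small standard $\eta>0$ holds for all sufficiently large infinitesimal $\eta$.

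A \emph{ring} is a closed curve in the cylinder which is a graph $s=s(\mathrm{Im}\,t)$ of slope at most $1$. A \emph{circle} is a ring $s=\mathrm{const}$.
The number $\nu=\frac1{2\pi i}\oint\sigma\,dt$ of zeros of $f$ enclosed by a ring satisfies $1\ll\nu\ll s$.
If $\sigma'/\sigma\simeq0$ on the ring, then $\sigma\sim\nu$ there. A point $t$ is \emph{good} if
\[
1\ll\log|\sigma|=O(\log s),\qquad \log|f|\gg s .
\]

\begin{lemma}\label{size}
Let $\gamma$ be a ring on which $\sigma$ is infinite.

\noindent(i) If $\sigma=O(s)$ on $\gamma$, then all points of $\gamma$ are good.

\noindent(ii) Let $m\ge1$. If $f$ has no zero within distance $1/m$ of $\gamma$, and $|\sigma'|\gtrsim m|\sigma|$ on $\gamma$, then $\min_\gamma|\sigma|\ll s$.
\end{lemma}

\begin{proof}
(i) The oscillation of $\log|f|$ on $\gamma$ is $O(s)$, and its maximum is $\gg s$ by the maximum principle.

(ii) We have $\sigma'=-\sum az/(z-a)^2$, summed over the zeros of $f$.
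A zero $a$ contributes $O(me^{-|s-\log|a||})$ to $\oint|\sigma'||dt|$. The total is $o(ms)$.
\end{proof}

We often sweep a zero-free region by rings, on each of which $|\sigma|$ has constant order of magnitude and either $\sigma\asymp\nu$ or $|\sigma'|\asymp m|\sigma|$.
If $\sigma\ll s$ initially, then $|\sigma|$ never reaches $s$, as one sees by applying (ii) to a slightly earlier ring. Thus all these rings are good.

\subsection{Newton polyhedra at the nodes}

By Hironaka's theorem there are a smooth projective variety $Y$ with function field $K$ and a simple normal crossing divisor $B\subset Y$ with the following properties.
The function $\sigma$ is a morphism $Y\to\C P^1$. The divisor $B$ contains the zeros and poles of $z,f,\sigma,\sigma',\sigma''$. The vector field $d/dt$ is regular outside $B$.
The solution defines a holomorphic curve $\phi:\C/2\pi i\Z\to Y$. We say that $t$ is near $P\in Y$ if $\phi(t)$ is.

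At each point of $Y$, the functions $z,f,\sigma$ are units times monomials in local equations of the components of $B$.
A \emph{node} is a point on four components at which the three exponent vectors are linearly independent.
At a node we multiply the local equations $x_1,\dots,x_4$ by units so that $z,f,\sigma$ are exactly Laurent monomials. The space
\[
H=\mathrm{span}_\C\{x_1'/x_1,\dots,x_4'/x_4\}
\]
then contains $1$, $\sigma$ and $\sigma'/\sigma$.

\begin{lemma}\label{newton}
After blowing up strata of $B$, the following holds at every node. Each nonzero $h\in H$ is a unit times a monomial.
For nonzero $h_1,h_2\in H$, one of $h_1/h_2$ and $h_2/h_1$ is holomorphic.
\end{lemma}

\begin{proof}
Multiply $H$ by a monomial to make its elements holomorphic. Let $\mathfrak a(h)$ be the ideal generated by the monomials in the Taylor series of $h$.
The ideal $\sum_h\mathfrak a(h)$ has finitely many minimal generators, so it equals $\mathfrak a(h)$ for all $h$ outside finitely many hyperplanes.
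By induction on $\dim H$, only finitely many ideals $\mathfrak a(h)$ occur. Blow up strata until all of them are principal.

Each new node lies over an old one, and its coordinates are monomials in the old coordinates. Thus $H$ is unchanged, and the first assertion follows.
Applied to a generic combination of $h_1$ and $h_2$, it shows that one of their monomials divides the other.
\end{proof}

We use this lemma constantly in the following form. If a ratio of elements of $H$ is finite at one point near a node, then it is holomorphic at the node.
In particular, it has the same standard part at all points near the node.

\begin{lemma}\label{nopole}
Suppose that a ring lies near a node $P$.

\noindent(i) If $\omega$ is the monomial of $h\in H\setminus\{0\}$, then $(\omega'/\omega)/h$ is not a unit at $P$.

\noindent(ii) No coordinate $x_i$ vanishes at a point $t$ near $P$.
\end{lemma}

\begin{proof}
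(i) Otherwise $(1/\omega)'\sim c$ on the ring, whereas $\oint(1/\omega)'dt=0$.

(ii) If $x_i(t_1)=0$, the monomial $\omega_1$ of $x_i'/x_i$ has a simple pole at $t_1$. So $h=\omega_1'/\omega_1$ has a simple pole with residue $-1$.
The same is true of $\omega'/\omega$, where $\omega$ is the monomial of $h$. Their ratio equals $1$ at $t_1$ and is therefore a unit, contrary to (i).
\end{proof}

\subsection{Scales and admissible curves}

A \emph{scale} is an expression $\Lambda=f^{\alpha_1}z^{\alpha_2}\sigma^{\alpha_3}$ with rational exponents. Branches are chosen by continuity.
It is \emph{small} if its first nonzero exponent is negative.
At good points a small scale is $O(|\sigma|^{-c})$ with $c>0$, and it is $O(e^{-cs})$ unless it is a power of $\sigma$.
On a ring where $\sigma\sim\nu$, a small scale has negative winding number unless it is a power of $\sigma$, in which case the winding number is zero.

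No scale other than $1$ is $\asymp1$ at a good point. Hence a good point is near a node, or near a point on exactly three components of $B$ whose local equations are units times small scales.
An irreducible component $\Gamma$ of such a triple intersection is called \emph{admissible}.
Let $\mu(\Gamma)\ge1$ be the absolute value of the determinant of the orders of $z,f,\sigma$ along the three components.

Distinct scales have different orders of magnitude, so one term dominates each Taylor expansion along $\Gamma$.
Thus, for $g\in K^*$, there are a scale $\Lambda$ and a root $\bar g$ of a nonzero rational function on $\Gamma$ such that
\begin{equation}
g\sim\Lambda\,\bar g
\label{lead}
\end{equation}
at good points near the points of $\Gamma$ outside a finite set.

A coordinate $x$ at a node $P$ is \emph{admissible} if its axis is, and we write $\mu(x)$ for the number attached to the axis.
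Every monomial then has a unique form $x^j\Lambda$, and $\Lambda$ is small for the three other coordinates. If $x$ and $y$ are distinct admissible coordinates, then
\begin{equation}
x=y^{-\mu(x)/\mu(y)}\Lambda,\qquad \Lambda\ \text{small}.
\label{edge}
\end{equation}
To see this, write $x=y^j\Lambda$. Taking determinants with the exponent vectors of $z,f,\sigma$ gives $|j|=\mu(x)/\mu(y)$.
Since $\Lambda$ and $\Lambda^{-1/j}$ are both small, $j<0$.

A good point near $P$ is \emph{$x$-shallow} if $\log(1/|x|)\ll\log|\sigma|$.
If such a point exists, $x$ is not a scale and the other coordinates are $x^j\Lambda$ with $\Lambda$ small. So $x$ is admissible.
At $x$-shallow points, every nonzero standard meromorphic germ satisfies
\begin{equation}
g\sim cx^j\Lambda ,
\label{shallow}
\end{equation}
with $c,j,\Lambda$ depending only on $g$ and $x$. If $1\lesssim|g|\le s$ at one such point, then $\Lambda=\sigma^b$ with $b\ge0$.

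\subsection{Loops}

An \emph{outgoing loop} of \emph{degree} $m\geq1$ for $x$ is a ring on which $|x|$ is constant and $x$ has winding number $m$, such that all points within distance $1/m$ of it are $x$-shallow and satisfy
\begin{equation}
x'/x\sim m,\qquad \sigma\sim Ax^k .
\label{out}
\end{equation}
Here $A$ is a constant, $k\ge0$ is a standard rational number, and $m$ may be infinite.
An \emph{incoming loop} of degree $m$ for $y$ is defined likewise, with winding number $-m$ and
\begin{equation}
y'/y\sim -m,\qquad \sigma\sim Ay^{-k}.
\label{in}
\end{equation}
The \emph{index} of the loop is $m/\mu(x)$, respectively $m/\mu(y)$.

\begin{lemma}\label{loop}
For an outgoing loop put $\chi=\sigma x^{-k}$. Then $m\ll s$, and $\sigma\ll s$ on the loop.
At the node, $x'/x$ is a unit times $\chi^b$ with $b\ge0$, and $(\chi'/\chi)/(x'/x)$ is holomorphic and vanishes.
The numbers $k,b$ depend only on the node and on $x$, and $b=0$ if and only if $m$ is finite.
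The same holds for incoming loops with $\chi=\sigma y^k$.
\end{lemma}

\begin{proof}
The coordinate $x$ is a unit times an element of $K$, which has $o(s)$ zeros and poles inside the loop. So $m\ll s$.
If $k=0$ then $\sigma\sim\nu$, and if $k>0$ then Lemma \ref{size}(ii) applies.
By (\ref{shallow}), the monomial of $x'/x$ is $x^j\sigma^b$ with $b\ge0$, and (\ref{out}) forces $j=-bk$.
Cauchy's estimate gives $\chi'/\chi\ll m$ on the loop, and Lemma \ref{newton} gives the assertion on the ratio.
In particular, $k$ is the value of $d\log\sigma/d\log x$ at the node. Finally, $\chi$ is infinite on the loop.
\end{proof}

\section{Local analysis at the nodes}

In this section we find a circle near a node, show how the solution leaves the node, and compare the indices before and after a node.

\subsection{A starting circle}

A node is \emph{quiet} if $\sigma'/\sigma$ is holomorphic and vanishes there.

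\begin{proposition}\label{start}
Some circle lies near a quiet node.
\end{proposition}

\begin{proof}
The function $F=f^2\sigma'$ is entire. Consider $\sum e^{-|s-\log|a||}$, summed over the zeros $a\ne0$ of $fF$. Its mean over $[s,2s]$ is infinitesimal.
Hence the sum is infinitesimal at some $s_1$, and therefore on an interval of infinite length centered at $s_1$.
On the corresponding annulus, $\sigma\simeq\nu$, $\sigma'\simeq0$ and $\sigma'\sim Cz^l$. Here $l\ne0$ because $\sigma'$ has mean zero.
All points of the annulus are good. It suffices to find a circle near a node with $\sigma'\simeq0$ on it.
Note that $\sigma'\asymp\Lambda$ for some scale $\Lambda$ at any good point which is not near a node.

(i) Suppose that $\log|\sigma'|=o(s)$ on the circle $s=s_1$.
After a small shift of the circle, $\log|\sigma'|-\alpha\log\nu$ is infinite for every standard rational $\alpha$.
Then every point of the circle is near a node. By connectedness it is always the same node.

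(ii) Otherwise $\log|\sigma'|\le-cs_1$ on this circle, with $0<c<1$. Put
\[
N(s)=s^{-1}\log M(e^{4s},F),\qquad L(s)=\sqrt{sN(s)},
\]
so that $N+\log s\ll L\ll s$. Let $\lambda(s)$ be the maximum of $\log|\sigma'|$ on a circle.
As long as $\lambda\le0$ to the right of $s_1$, we have $\sigma=\nu+O(1)$, the function $\lambda$ is convex, and
\[
\lambda(s)=\log M(e^s,F)-2\log M(e^s,f)+O(1).
\]
By convexity of $\log M(e^s,F)$, the function $\lambda$ increases by $O(N)$ on an interval of length at most $1$.

Since $f$ has further zeros, there is a first $s>s_1$ with $\lambda(s)=-L(s)$, and $s-s_1$ is infinite.
The negative part of the Laurent series of $\sigma'$ is $O(e^{-cs})$ there, and there is no constant term. So Schwarz's lemma gives $\lambda(s)-\lambda(s-1)\ge1/2$.
At a maximum point of $|\sigma'|$ on this circle, $\sigma''/\sigma'$ lies between the one-sided derivatives of $\lambda$. Hence $1/2\le\sigma''/\sigma'=O(N)$.

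This point is near a node, because $\log s\ll L\ll s$. At that node $\sigma''/\sigma'$ is a unit times $(\sigma')^j\Lambda$.
The bounds just obtained force $j=0$ and $\Lambda=\sigma^b$.
Now move along the circle. As long as $\log|\sigma'|\ge-2L$, we stay near the node and $\sigma''/\sigma'=O(N)\ll L$. Thus we go all the way round.
\end{proof}

Fix such a circle $s=s_0$ and an infinitesimal $\delta_0\ge1/\log n(s_0)$ which bounds the four coordinates on it.
An \emph{anchor} is a circle with $s\ge s_0$ which $\phi$ maps into the polydisc $\{|x_i|\le\delta_0\}$ at a quiet node.
The set of anchors is internal, so that minimization and induction are valid on it.

\subsection{Leaving a node}

\begin{proposition}\label{leave}
On an anchor, exactly one admissible coordinate $x$ has a positive winding number $m$. The anchor is followed by an outgoing loop of degree $m$ for $x$.
\end{proposition}

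We call $m/\mu(x)$ the index of the anchor.

\begin{proof}
Move the circle to the right until some coordinate $x$ reaches the modulus $\delta=\sqrt{\delta_0}$, at a point $t_1$.
This must happen, because $f$ has no zeros before then by Lemma \ref{nopole}(ii).
On the annulus swept out, $\sigma\sim\nu$ and all points are good. The point $t_1$ is $x$-shallow, so $x$ is admissible.

Put $h=x'/x$. If $h\simeq0$, then $\log x$ has constant mean and infinitesimal oscillation on the circles, and $|x|$ cannot grow from $\delta_0$ to $\delta$.
So $|h|\gtrsim1$ near the node. Let $\omega=x^j\Lambda$ be the monomial of $h$.
Evaluating at $t_1$, we see that either $\Lambda=\sigma^b$, or $|\Lambda|\ge e^{cs}$ with $c>0$.
In both cases $\Lambda'/\Lambda\ll h$ at $t_1$. Thus $(\omega'/\omega)/h\simeq j$, and $j=0$ by Lemma \ref{nopole}(i).

Suppose that $|\Lambda|\ge e^{cs}$. Take $g\in K$ such that $g/x$ is a unit, and an arc of the anchor of length $s^{-2}$ at distance at least $s^{-2}$ from the zeros and poles of $g$.
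By (\ref{had}), $\log g$ changes by $O(s)$ along the arc. But $\Lambda\sim\mathrm{const}$ on the arc, so $\log x$ changes by $\asymp s^{-2}|\Lambda|$. This is a contradiction.

Hence $h\sim c\nu^b$, that is, $h\sim m$ with $m$ the winding number of $x$. Since $|x|$ has increased, $m>0$.
On the last circle $\log|x|$ oscillates by $o(m)$. So each horizontal ray reaches $|x|=\delta$ after a further infinitesimal distance, along which the points stay good.
They also stay near the node. Indeed, another coordinate $x^j\Lambda$ is infinitesimal if $j\ge0$. If $j<0$, its modulus decreases, because $\mathrm{Re}\,(\Lambda'/\Lambda)\le o(1)$ for a small scale.

The level curve $|x|=\delta/10$ is the required loop, with $k=0$. By (\ref{edge}), any other admissible coordinate has negative winding number.
\end{proof}

\subsection{Crossing a node}

Consider an incoming loop for $y$ at a node $Q$. The monomial $1/\sigma$ is holomorphic at $Q$.
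A product of small scales is a power of $\sigma$ only if each factor is, and at most one coordinate other than $y$ has the form $y^j\sigma^\alpha$. Therefore
\begin{equation}
1/\sigma=x^py^q,\qquad p>0,\quad q\ge0,
\label{pq}
\end{equation}
for one coordinate $x$. The scales of the remaining coordinates $x_3,x_4$ are $O(e^{-cs})$.

\begin{proposition}\label{cross}
Let an incoming loop at $Q$ have index $I$ and constants $A,k$.

\noindent(i) If $q>0$, then $k<q$, and the loop is followed by an outgoing loop for $x$ with index $(1-k/q)I$ and constant $A^{q/(q-k)}$.

\noindent(ii) If $q=0$, the loop is followed by an anchor of index less than $I$.
\end{proposition}

\begin{proof}
Choose an infinitesimal $\delta$ which is infinitely larger than all coordinates on the loop, and $L$ with $m+\log s\ll L\ll s$.
Regard $t$ as a function of $\log y$, and continue it along the rays $\arg y=\mathrm{const}$ with $r=|y|$ decreasing. This gives closed curves $\gamma_r$.
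We continue as long as $r\ge e^{-L}$, all coordinates have modulus at most $\delta$, $|y'/y+m|\le m/2$, and $|\sigma|\le s$.

We claim that $\chi=\sigma y^k\sim A$ throughout. Put $\rho=\chi'/\chi\in H$.
If $\rho\simeq0$ near $Q$, then $\log\chi$ has infinitesimal oscillation on $\gamma_r$, and its mean with respect to $\arg y$ does not depend on $r$. The claim follows in this case.

Otherwise $1\lesssim|\rho|\ll m$ by Lemma \ref{loop}. Then $m$ is infinite, $b>0$, and $\chi\asymp A$ throughout.
By (\ref{shallow}), $\rho$ is a unit times $\chi^\alpha y^l$. Here $l\neq0$, since $\oint\rho\,dt=0$ on the loop.
Thus $d\log\chi/d\log y$ is infinitesimal, and is comparable to a constant multiple of $r^l$.
Its integral along a ray is bounded by a finite multiple of its maximum. This proves the claim.

It follows that $y'/y\sim-m$, that the $\gamma_r$ are rings, and by Lemma \ref{size} that they are good with $|\sigma|<s$.
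The coordinates $x_3,x_4$ remain $O(e^{-cs})$. So the continuation can stop only at $r=e^{-L}$ or at $|x|=\delta$, and
\[
x^p\sim A^{-1}y^{k-q}.
\]

(i) Since $|\sigma|<s$, (\ref{pq}) shows that $|x|$ reaches $\delta$ first. This requires $k<q$.
The level curve $|x|=\delta/10$ is an outgoing loop of degree $m(q-k)/p$, on which $\sigma\sim A^{q/(q-k)}x^{kp/(q-k)}$.
By (\ref{edge}), $\mu(x)/\mu(y)=q/p$, which gives the index.

(ii) Now $x=\sigma^{-1/p}$ stays $\ll\delta$, so $r$ reaches $e^{-L}$. Since $|\sigma|<s$, we have $k=0$.
The estimates $1\lesssim|\rho|\ll m$ and $|\rho|\asymp|A|^\alpha r^l$ with $l\ne0$ are incompatible at $r=e^{-L}$. Hence $\rho\simeq0$, and $Q$ is quiet.

The region $e^{-L}\le r\le e^{-L/2}$ has infinite width, so it contains an anchor.
The admissible coordinate $\tilde x$ with positive winding number is neither $x$ nor $y$.
So in (\ref{edge}) for $\tilde x$ and $y$, the scale is not a power of $\sigma$ and has negative winding number.
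Thus the winding number of $\tilde x$ is less than $m\mu(\tilde x)/\mu(y)$.
\end{proof}

\section{The motion along an admissible curve}

The aim of this section is to show that the degree is conserved between two nodes.

\begin{proposition}\label{bubble}
An outgoing loop at $P$ along the admissible curve $\Gamma$ is followed by an incoming loop of the same degree along $\Gamma$ at a node $Q$.
The node $Q$ depends only on $P$ and $\Gamma$. The constants $A$ of the two loops have the same order of magnitude.
\end{proposition}

We use the following case of the classification of uniformizable affine structures by Guillot and Rebelo \cite[Prop.~7]{GR}, see also \cite[Sec.~2.2]{Gui}.

\medskip\noindent\textbf{(GR)}
Let $\Gamma$ be a compact curve with an affine structure outside a finite set. Suppose that the developing map $\tau$ takes different values at the ends of every path whose ends are different.
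Suppose also that $\tau-\log x$ is holomorphic at a point $P$ with local coordinate $x$.
Then $\Gamma$ is rational, and the inverse of $\tau$ is $\Psi(e^\tau)$, where $\Psi$ is a rational map of degree $1$ or $2$, unramified at $0$ and $\infty$, with $\Psi(0)=P$.

\subsection{The rescaled solution}

Continue $t$ as a function of $\log x$ from the loop up to $|x|=x_0$, where $x_0$ is small and standard.
By Lemma \ref{loop}, $d\log\chi/d\log x$ is holomorphic and vanishes at $P$.
At good points the other coordinates are $O(|\sigma|^{-c})$, and the length of the integration is $\ll\log|\sigma|$. Hence
\[
\chi\sim A\,u_1(x),\qquad m\,\frac{dt}{d\log x}\sim u_2(x),
\]
where $u_1,u_2$ are standard holomorphic functions equal to $1$ at $0$.
By Lemma \ref{size}, the rings stay good and $A\ll s$.
The successive points $t_j$ at which $x=x_0$ satisfy
\begin{equation}
m(t_{j+1}-t_j)\simeq2\pi i,\qquad t_{j+m}=t_j+2\pi i .
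\label{windows}
\end{equation}

Take $X\in K$ which restricts to a nonconstant function on $\Gamma$. Compare (\ref{lead}) with the formulas above.
There is a finite set $E\subset\Gamma$ such that, at good points near $\Gamma\setminus E$,
\begin{equation}
X'\sim\sigma^b a_1,\qquad \frac{d\log\sigma}{dX}\simeq a_2 .
\label{limit}
\end{equation}
Here $a_2$ is a rational function on $\Gamma$, and $a_1$ is a root of a nonzero rational function.

Since $m\asymp|A|^b$, we can continue $t$ from $t_0$ as a function of $X$ along any standard path in $\Gamma\setminus E$.
The points stay good, because $\sigma\asymp A$ and $\log f$ changes by $O(A/m)\ll s$.
The standard parts $\tau$ of $m(t-t_0)$ and $\hat\sigma$ of $\sigma/|A|$ satisfy
\begin{equation}
d\log\hat\sigma=a_2\,dX,\qquad d\tau=c\,\hat\sigma^{-b}\,dX/a_1 .
\label{aff}
\end{equation}
Thus $\tau$ is the developing map of an affine structure which depends only on $\Gamma$.

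If two paths lead to the same value of $\tau$, then after an infinitesimal adjustment they lead to the same value of $t$.
Since $\phi$ is single-valued, they end at the same point of $\Gamma$ with the same value of $\hat\sigma$. Hence (GR) applies.
For $\tau$ outside a discrete periodic set we obtain
\begin{equation}
\phi(t_j+\tau/m)\simeq\Psi(e^\tau),\qquad \sigma(t_j+\tau/m)\sim|A|\,\hat\sigma(\tau+2\pi ij),
\label{resc}
\end{equation}
where a constant factor has been absorbed in $\Psi$, and $\hat\sigma(\tau+2\pi i)=e^{2\pi ik}\hat\sigma(\tau)$. Put $Q=\Psi(\infty)$.

The function $m|A|^{-1}\log|f(t_0+\tau/m)/f(t_0)|$ is subharmonic.
By the maximum principle, its standard part $\mathrm{Re}\int\hat\sigma\,d\tau$ is bounded above around each exceptional point.
So $\hat\sigma$ has at most simple poles, with positive residues. In the variable $w=e^{\tau/l}$, where $l$ is the denominator of $k$,
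\[
\hat\sigma=r_0+\sum_i\frac{r_iw}{w-w_i}+G(w),\qquad r_i>0 .
\]
The sum is finite, $G$ is entire with $G(0)=0$, and $r_0$ is $1$ if $k=0$ and $0$ if $k>0$.

\subsection{The end of the curve}

Let $y$ be the coordinate along $\Gamma$ in a chart at $Q$.

\begin{lemma}\label{poly}
$G$ is a polynomial.
\end{lemma}

\begin{proof}
Suppose not. Then $d\log\hat\sigma$ has a multiple pole at $w=\infty$.
Also $b=0$, since otherwise (\ref{aff}) makes $\hat\sigma$ algebraic.
So $m$ is standard, and $\sigma'/\sigma$ restricts to a rational function on $\Gamma$ with a pole at $Q$. Hence $Q$ is a node.
By (\ref{resc}), overspill and Lemma \ref{newton}, near $Q$ we have
\[
y'/y\sim-m,\qquad \sigma'/\sigma\sim v:=cy^{-j},\qquad j\ge1 .
\]
Follow a curve tending to $w=\infty$ on which $\hat\sigma\to+\infty$. On it, $\log\hat\sigma$ is asymptotic to $v/(jm)$.
Overspill gives a $y$-shallow point at which $\sigma$ and $v$ have infinitesimal arguments.

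From this point, increase $\log\sigma$ by real increments until $|\sigma|=s^4$. We have
\[
\frac{dv}{d\log\sigma}\sim jm,\qquad \frac{dt}{d\log\sigma}\sim\frac1v,\qquad \frac{d\log f}{d\log\sigma}\sim\frac\sigma v .
\]
Thus $v$ keeps an infinitesimal argument and increases by $O(\log|\sigma|)$, the point $t$ moves by $O(\log s)$, and $|f|$ increases.
So the point remains good and $y$-shallow. At the end $\log|f|>s^3$, contrary to (\ref{slow}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{bubble}]
By Lemma \ref{poly} and the positivity of the $r_i$, the function $\hat\sigma$ has a pole or a positive value at $w=\infty$.
Moreover $y(\Psi(e^\tau))$ is asymptotic to $ce^{-\tau}$.

Let $\eta$ be small and standard. By (\ref{windows}) and (\ref{resc}), the arcs $|y|=\eta$ belonging to consecutive $t_j$ join into a ring, and $y$ makes one negative turn for each $j$.
Its winding number is therefore exactly $-m$. By overspill we may take $\eta$ infinitesimal.
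We obtain a ring with all the properties of an incoming loop, with an exponent $k_1\ge0$ and a constant $\asymp A$.
It remains to show that $Q$ is a node.

Suppose that $Q$ lies on only three components of $B$. Then $\sigma'/\sigma$ is a unit times a scale $\Lambda$.
Since $y'$ has poles only on $B$, at all good points of the chart we have
\[
y'=\sigma^b\,(g(y)+o(1)),
\]
where $g$ is standard and holomorphic, with a simple zero at $0$.

If $k_1>0$, then $\sigma$ winds along the ring while $y'/y\sim-m$. Hence $b=0$, $m$ is standard, and $\Lambda=1$.
If $k_1=0$, then $\Lambda$ is small. Otherwise the bound $|\sigma'/\sigma|\le s$ would make $\Lambda$ a power of $\sigma$, and $\sigma'\sim\mathrm{const}$ would contradict $\oint\sigma'dt=0$.

Fix a small standard $\eta_1$. Translate the ring to the right as long as $|y|\le\eta_1$ and $\nu/2\le|\sigma|\le s$.
The translates are good, so the other three coordinates stay infinitesimal.
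If $k_1>0$, then $\sigma'/\sigma$ stays close to $k_1m$. If $k_1=0$, then $\sigma\sim\nu$.
In both cases $|y|$ decreases wherever $|y|=\eta_1$, and the bounds on $\sigma$ persist by Lemma \ref{size}.
So the translation never stops, and $f$ has no zeros to the right of the ring. This is a contradiction.
\end{proof}

\section{Reduction to a vector field on a surface}

We now combine the local results. They confine the solution to a cycle on a surface, up to errors smaller than every power of $1/\nu$.

\subsection{The cycle}

The indices of anchors are positive and have bounded denominators. Take an anchor of minimal index.
Apply Proposition \ref{leave}, and then Propositions \ref{bubble} and \ref{cross} alternately.
The index never increases, so case (ii) of Proposition \ref{cross} never occurs. We can therefore continue for any standard number of steps.

Each pair of a node and an outgoing curve determines the next pair. So the sequence becomes periodic:
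\[
P_1\xrightarrow{\ \Gamma_1\ }P_2\xrightarrow{\ \Gamma_2\ }\cdots\longrightarrow P_1 .
\]
Suppose that $k>0$ at some node of this cycle. In one period, the degree would be multiplied by a standard factor less than $1$, and $|A|$ by an infinite factor.
This contradicts the relation $m\sim|c||A|^b$, $b\geq 0$, of Lemma \ref{loop}.
Thus $k=0$ and $A\sim\nu$ at every node of the cycle. The degree $m_i$ on $\Gamma_i$ is the same in every period.

\begin{lemma}\label{count}
The number $d$ of zeros of $f$ in one period is positive. Each $g\in K^*$ has $O(d)$ zeros and poles in that period.
\end{lemma}

\begin{proof}
Let $g\in K^*$ be entire. By (\ref{shallow}), its winding number on the outgoing loop at $P_1$ is $jm_1+\alpha_1\nu+\alpha_2$.
So it has exactly $\alpha_1d$ zeros in the period. Every element of $K^*$ is a quotient of such functions.
By (\ref{resc}), $X-c$ has a zero in the period for generic $c$. Hence $d\neq0$.
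\end{proof}

\subsection{Closed orbits}

At $P_i$, let $x$ be the outgoing and $y$ the incoming coordinate, as in (\ref{pq}). Both axes lie in $\{x_3=x_4=0\}$.
The divisors $x_3=0$ and $x_4=0$ are the two components of $B$ through either axis along which $\sigma$ is finite.
Hence the whole cycle lies on one smooth projective surface $S\subset Y$.

The space $H$ at $P_i$ is spanned by $1,\sigma,x'/x,y'/y$. By Lemma \ref{loop}, none of these has a pole along $x_3=0$ or $x_4=0$.
Therefore $d/dt$ is tangent to $S$ and restricts to a rational vector field $V$ on $S$.

Write $a\doteq b$ if $a-b=O(\nu^{-N})$ for every standard $N$.
At the good points considered above, the distance from $\phi$ to $S$ is $O(e^{-cs})\doteq0$. We shall use the following identity principle:
a standard meromorphic germ which is $\doteq0$ at a point $\epsilon_0$ with $|\epsilon_0|\asymp\nu^{-c}$, $c>0$, vanishes identically.

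\begin{lemma}\label{closed}
The degrees $m_i$ are finite. The field $V$ is holomorphic at $P_i$, and $\exp(2\pi iV)$ is the identity in a neighborhood of $P_i$.
\end{lemma}

\begin{proof}
Write $m=m_i$. At $P_i$, the function $dt/d\log x$ is holomorphic, and so is $d\log y/d\log x$, with value $-p/q$.
Let $l$ be the denominator of $p/q$. It divides $m$, since $y$ has winding number $-mp/q$ on the outgoing loop.

On $S$, start at the point $(x,y)=(x_0,\epsilon)$ and follow the leaf over $l$ turns of the circle $|x|=x_0$.
Let $h(\epsilon)=\epsilon+O(\epsilon^2)$ be the final value of $y$, and put
\[
T(\epsilon)=\int dt,\qquad \kappa(\epsilon)=\frac1{T(\epsilon)}\int\sigma\,dt .
\]
These are standard meromorphic germs.

The values $\epsilon_j=y(t_{jl})$ of our solution have period $m/l$ in $j$ and satisfy $\epsilon_{j+1}\doteq h(\epsilon_j)$.
By (\ref{pq}) and (\ref{resc}), $\epsilon_j^q\sim\epsilon_0^q\asymp1/\nu$. As consecutive ratios are $\simeq1$, all $\epsilon_j\sim\epsilon_0$.
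Since $m\asymp\nu^b$, summation gives $\sum_j(h(\epsilon_j)-\epsilon_j)\doteq0$. This forces $h$ to be the identity. Hence $\epsilon_j\doteq\epsilon_0$, and
\begin{equation}
T(\epsilon_0)\doteq2\pi il/m,\qquad \kappa(\epsilon_0)\doteq\nu .
\label{per}
\end{equation}

Suppose that $m$ is infinite. Then $T$ has a zero of finite order at $0$.
Since $m$ is the same in every period, the first relation leaves only finitely many values for $\epsilon_0$, up to $\doteq$.
The second relation then makes $\nu$ repeat, contrary to Lemma \ref{count}.

So $m$ is finite, and $x'/x$ and $y'/y$ are units. By (\ref{per}), $T$ is the constant $2\pi il/m$.
Thus $\exp(2\pi iV)$ is the identity on an open set, and hence around $P_i$.
\end{proof}

The imaginary time flow is a circle action, so it is linearized by averaging. In new coordinates on $S$ at $P_i$,
\begin{equation}
V=m_i\,x\frac{\partial}{\partial x}-m_{i-1}\,y\frac{\partial}{\partial y}.
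\label{lin}
\end{equation}
Let $J_i$ be the first integral $x^{m_{i-1}/g}y^{m_i/g}$, where $g=\gcd(m_{i-1},m_i)$. Its nonzero level sets are connected.
The mean $\kappa_i$ of $\sigma$ over the circle action is a meromorphic function of $J_i$.
It has a pole at $J_i=0$, because $\kappa_i/\sigma$ is holomorphic and equals $1$ at $P_i$.

\subsection{Continuation across the zeros}

Let $\Sigma_i=\{(x_0,\epsilon)\}$ be a small transversal to $\Gamma_i$ in the chart (\ref{lin}). Put
\[
\psi_i(\epsilon,t)=\exp(tV)(x_0,\epsilon),\qquad \mathcal C=\{0\le\mathrm{Re}\,t\le R\}/2\pi i\Z ,
\]
where $R$ is standard and so large that $\psi_i(0,R)$ lies in the chart at $P_{i+1}$.
The field $V$ is holomorphic along $\Gamma_i$ outside a finite set. So $\psi_i$ can be continued along paths in $\mathcal C$ minus finitely many small discs.

Along these paths, the equations for two coordinates along $S$ differ from those of $V$ by terms $\doteq0$.
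Gronwall's inequality gives $\phi(t_0+t)\doteq\psi_i(\epsilon_0,t)$, for suitable $t_0$ and $\epsilon_0\asymp\nu^{-1/q}$.
Since $\phi$ is single-valued, so is $\psi_i$, by the identity principle.
The number of zeros of $f$ in $t_0+\mathcal C$ is $\doteq d_i(\epsilon_0)$, where
\[
d_i(\epsilon)=\kappa_{i+1}(\psi_i(\epsilon,R))-\kappa_i(\psi_i(\epsilon,0))
\]
is a standard meromorphic germ.

\begin{lemma}\label{const}
Each $d_i$ is a constant.
\end{lemma}

\begin{proof}
Suppose that some $d_i$ has a pole. The node $P_1$ is quiet, since $k=0$ and $m_1$ is finite.
By (\ref{pq}), each passage through $P_1$ contains an anchor on which $x$ has positive winding number.

Starting from \emph{any} such anchor, Propositions \ref{leave}, \ref{cross} and \ref{bubble} lead round the same cycle to another one.
Each node is crossed in time $O(\log\nu)$, and $f$ acquires $\gtrsim\nu^c$ zeros along $\Gamma_i$, with $c>0$.
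So every such anchor $s$ is followed by another one $\tilde s$ with
\[
n(\tilde s)-n(s)\ge\tilde s-s\ge1 .
\]
This is an internal statement. By induction it contradicts $n(s)=o(s)$.

Hence $d_i(\epsilon_0)$ is $\doteq$ a standard integer, and the identity principle applies.
\end{proof}

In particular, $d=\sum d_i$ is a standard positive integer.

Next we extend $\psi_i$ into the discs. Let $g\in K$ be one of the coordinate functions of an affine open subset of $Y$ which meets $\Gamma_i$.
We may assume that the poles of $g(\psi_i(0,t))$ lie in the discs.
By Lemma \ref{count}, $g(t_0+t)$ has at most $N$ poles in a disc, with $N$ standard.
Therefore its moments $\oint t^{j+l}g\,dt$ over the boundary, for $j\ge0$ and $0\le l\le N$, form a matrix of rank at most $N$.

By the identity principle, applied to the minors, the same is true of $g\circ\psi_i(\epsilon,\cdot)$ for all $\epsilon$.
Hence there is a nonzero polynomial $W(\epsilon,t)$ in $t$, with coefficients holomorphic in $\epsilon$, such that all moments of $W\cdot(g\circ\psi_i)$ vanish.
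This product extends holomorphically into the disc, so $g\circ\psi_i$ extends meromorphically.
We have reached a statement in which no infinitesimals appear.

\begin{proposition}\label{data}
There are a smooth projective surface $S$, a rational vector field $V$ on $S$, and a closed chain of curves $\Gamma_i$ joining points $P_i$, such that:

\noindent(i) At $P_i$, the field $V$ has the form (\ref{lin}) with positive integers $m_i,m_{i-1}$, and the axes are $\Gamma_i$ and $\Gamma_{i-1}$.

\noindent(ii) The flow from $\Sigma_i$ extends to a meromorphic map $\psi_i:\Sigma_i\times\mathcal C\to S$. It is holomorphic along both boundary circles and ends in the chart at $P_{i+1}$.

\noindent(iii) After one period, the leaf $J_1=J$ returns as the leaf $J_1=\varrho(J)$, where $\varrho$ is holomorphic, $\varrho(0)=0$, and
\[
\kappa_1(\varrho(J))=\kappa_1(J)+d .
\]
Here $\kappa_1$ has a pole at $0$, and $d\ge1$.
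\end{proposition}

In (iii), $\varrho$ is well defined because two points of $\Sigma_i$ with the same value of $J_i$ differ by an imaginary time shift.

\section{Intersection theory on the surface}

In this section we show that the data of Proposition \ref{data} cannot exist. All objects are standard from now on.

\subsection{A divisor of square zero}

By Seidenberg's theorem \cite{Bru}, we may blow up $S$ until the foliation defined by $V$ has only reduced singularities.
Then at most two invariant germs of curves pass through each point. The charts (\ref{lin}) are not affected.

By (iii), $\varrho'(0)$ is a root of unity. Repeating the chain, we may assume that $\varrho'(0)=1$.
The leaf through $\epsilon\in\Sigma_1$, $\epsilon\neq 0$, then returns to $\Sigma_1$ at a point $\epsilon^*$ with
\begin{equation}
\epsilon^*\ne\epsilon,\qquad \epsilon^*/\epsilon\to1\quad(\epsilon\to0).
\label{ret}
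\end{equation}

Start at a point where $\kappa_1$ is large and positive. By (iii), we obtain a solution $\Phi$ of $V$ which is holomorphic on the half-cylinder $\mathrm{Re}\,t\ge0$.
Its $j$-th return occurs at a time with $\mathrm{Re}\,t\ge j$, with $|J_1|\asymp j^{-c}$ for some $c>0$.

\begin{lemma}\label{miss}
Let $D\subset S$ be an irreducible curve which is invariant or is a polar curve of $V$. After shrinking $\Sigma_i$, we have $\psi_i^{-1}(D)\subset\{\epsilon=0\}$.
\end{lemma}

\begin{proof}
Otherwise $\psi_i^{-1}(D)$ contains a curve $\Delta$ on which $\epsilon$ is not constant. The map $\psi_i$ is holomorphic at generic points of $\Delta$, and has generic rank two.

If $\Delta$ is mapped to a point, infinitely many invariant germs pass through this point, which is impossible. So $\psi_i(\Delta)$ contains generic points of $D$.
If $D$ is invariant, the curves $\psi_i(\epsilon,\cdot)$ then lie in $D$, contrary to the rank.
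If $D$ is polar, then $\partial\psi_i/\partial t=V\circ\psi_i$ is unbounded at generic points of $\Delta$, which is again impossible.
\end{proof}

\begin{lemma}\label{Z}
There is an effective divisor $Z$ with invariant components, among them all the $\Gamma_i$, such that $Z\cdot D=0$ for every curve $D$ as in Lemma \ref{miss}. In particular, $Z^2=0$.
\end{lemma}

\begin{proof}
One period of the leaf through $\epsilon$ is a cylinder. Its boundary circles are the imaginary time orbits of $\epsilon$ and $\epsilon^*$.
Close it up by the imaginary time orbits through the segment $[\epsilon^*,\epsilon]\subset\Sigma_1$. We obtain a $2$-cycle $\mathbb T_\epsilon$.
By (\ref{lin}), (\ref{ret}) and Lemma \ref{miss}, it is disjoint from $D$ for small $\epsilon$.

Let $\epsilon\to0$. The area of the closing annulus tends to zero. In the charts (\ref{lin}), the leaf converges as a current to positive multiples of the two axes.
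After resolving the indeterminacies of $\psi_i$, the piece $\psi_i(\epsilon,\mathcal C)$ converges to the image of the total transform of $\{\epsilon=0\}$.

Thus $\mathbb T_\epsilon$ converges to an effective divisor $Z$. Its components are invariant, being limits of leaves.
The classes of $\mathbb T_\epsilon$ converge to the class of $Z$, so $Z\cdot D=0$.
\end{proof}

\subsection{Proof of the main theorem}

Besides the Hodge index theorem, we need three classical results.
\begin{itemize}
\item Curves with negative definite intersection matrix can be contracted to points of a normal surface \cite{Gra}.
\item If a holomorphic $\C^*$-action on a compact K\"ahler manifold has a fixed point, then every orbit has limits at $0$ and $\infty$ \cite{Som}.
\item On a compact K\"ahler manifold, a divisor with zero class in $H^2(\,\cdot\,,\C)$ is the residue divisor of a closed logarithmic $1$-form \cite{Kod}.
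\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
By the Hodge index theorem, the intersection form on $Z^\perp$ is negative semidefinite, and its null classes are the multiples of $Z$.
The polar curves of $V$ lie in $Z^\perp$. There are two cases.

(I) Their intersection matrix is negative definite, or there are none.
Contract them. By normality, $V$ extends holomorphically to the contracted surface, and its flow lifts to the minimal resolution.
This resolution is obtained from $S$ by contracting $(-1)$-curves, so it is projective.

By (\ref{lin}), $\exp(2\pi iV)$ is the identity. Thus $V$ generates a $\C^*$-action with the fixed point $P_1$, and $\Phi(t)$ has a limit as $\mathrm{Re}\,t\to\infty$.
But $\Phi$ accumulates on both axes of the chart at $P_1$. This is a contradiction.

(II) Some nonzero integral combination $D$ of the polar curves has $D^2=0$.
Replacing the coefficients by their absolute values does not decrease $D^2$, so we may take $D$ effective. Then $D$ is numerically equivalent to $cZ$ with $c>0$ rational.
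Let $\eta$ be a closed logarithmic form with residue divisor $cZ-D$. Its residue along $\Gamma_1$ is nonzero, because $\Gamma_1$ is not a polar curve.

The rational function $\eta(V)$ is holomorphic along the axes in the charts (\ref{lin}).
By Lemma \ref{miss}, $\eta(V)\circ\psi_i$ can have a pole only along $\{\epsilon=0\}$. It has none there, since it is holomorphic at $(\epsilon,t)=(0,0)$.
Hence $\eta(V)\circ\Phi$ is bounded on the half-cylinder, and equals $a+O(e^{-\mathrm{Re}\,t})$ for a constant $a$.

At the $j$-th return, $\eta(V)-a=O(e^{-j})$ while $|J_1|\asymp j^{-c}$.
So $\eta(V)-a$ vanishes to infinite order along $\Gamma_1$, and $\eta(V)=a$ identically.

Now integrate $\eta$ along the leaf from $\epsilon$ to $\epsilon^*$, and then back along $[\epsilon^*,\epsilon]$.
If $\theta(\epsilon)$ is the time spent on the leaf, the result is
\[
a\,\theta(\epsilon)+\int_{\epsilon^*}^{\epsilon}\eta .
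\]
Let $\epsilon\to0$ along a ray. The closed path varies continuously and avoids the poles of $\eta$, so this number is constant.
The integral tends to $0$ by (\ref{ret}), and $\theta(\epsilon)\to\infty$. Thus $a=0$, and the integral is identically zero.

On the other hand, the integral is asymptotic to $\mathrm{Res}_{\Gamma_1}(\eta)\log(\epsilon/\epsilon^*)$, which is nonzero by (\ref{ret}).
This contradiction shows that (\ref{slow}) is impossible.
\end{proof}

\end{document}
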